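# Polylogarithmic Complexity with Subquadratic Memory for Convex and Minimax Fixed-Point Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fixed-point iterations in $\mathbb R^n$ store $O(n)$ numbers and take a number of steps polynomial in $1/\varepsilon$. Cutting-plane methods take $\mathrm{poly}(n,\log(1/\varepsilon))$ steps but store an $n\times n$ matrix. We show that the faster rate does not require quadratic memory for the operators of smooth convex minimization and smooth convex-concave minimax optimization. Given values of an objective with $\rho$-Lipschitz Hessian, our randomized method finds an $\varepsilon$-fixed point in time $\mathrm{poly}(n,L)$ with $n^{5/3}\mathrm{poly}(L)$ bits of memory, where $L$ is of order $\log(n(1+\rho)/\varepsilon)$. The method stores low-dimensional random sections of the sublevel sets and recomputes its preconditioner from them. Its analysis rests on a new fact about convex bodies: a random section of dimension about $\sqrt m$ exposes curvature in $m$ directions.

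## 1 Introduction

Let $\mathbb T\colon\mathbb R^n\to\mathbb R^n$ be nonexpansive, with a fixed point in the unit ball. The Halpern iteration
$$y_{k+1}=\tfrac{k+1}{k+2}\,\mathbb T y_k,\qquad y_0=0,$$
achieves $|y_N-\mathbb Ty_N|\le 2/(N+1)$. Park and Ryu (2022) proved that no deterministic method does better when $n\ge 2N$.

Once $N$ exceeds the dimension, the picture changes. Cutting-plane methods reach accuracy $\varepsilon$ in $\mathrm{poly}(n,\log(1/\varepsilon))$ steps. However, they store $\Omega(n^2)$ numbers, and avoiding this cost is a main reason for using fixed-point iterations. This leaves a basic question:

> Can a method with $n^{2-\Omega(1)}$ memory have complexity polynomial in $n$ and $\log(1/\varepsilon)$?

To our knowledge, no such method was known even for the gradient step $\mathbb T=\mathbb I-\nabla f$ of a smooth convex function.

We answer the question affirmatively for convex minimization and convex-concave minimax problems. The result has two restrictions. The method reads objective values, and it needs a Lipschitz Hessian, although the Lipschitz constant enters only through its logarithm. We do not settle the question for nonsmooth objectives or for arbitrary nonexpansive operators.

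### 1.1 Preliminaries and notations

**Objectives.** Let $\mathcal F_\rho$ be the class of convex $C^2$ functions $f\colon\mathbb R^n\to\mathbb R$ with $f(0)=0$, $1$-Lipschitz gradient, $\rho$-Lipschitz Hessian, and a minimizer $x_\star$ in the unit ball. Write $f_\star=f(x_\star)$. The operator $\mathbb T=\mathbb I-\nabla f$ is nonexpansive, and
$$|x-\mathbb Tx|^2\le 2(f(x)-f_\star).$$
For $\varepsilon\in(0,1/2)$, set
$$L=\lceil\log(n(1+\rho)/\varepsilon)\rceil .$$
Other smoothness constants and radii reduce to these by scaling, and they enter $L$ logarithmically. By adding dummy variables, we assume that $n$ exceeds a large absolute constant. The letter $C$ denotes absolute constants.

**Oracle and memory.** The oracle takes a point with $O(L)$-bit coordinates and returns $f(x)$ to a requested accuracy $2^{-O(L)}$. It gives the same answer when a request is repeated. A first-order oracle provides this. Memory means all working storage, in bits. Random bits can be read only once.

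A matrix is *implicit* if its entries are $O(L)$-bit numbers that a deterministic polynomial-time procedure recomputes on demand from stored data and the oracle.

**Norms and Gaussians.** Write $|\cdot|$ for the Euclidean norm, $|u|_A=(u^\top Au)^{1/2}$, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. Throughout, $z\sim N(0,I_n)$. For a function $h$ with values in a Euclidean space, let $\|h\|_q=(\mathbb E|h(z)|^q)^{1/q}$, and let $h_j$ be its degree-$j$ Hermite component. Matrix values are measured in the Frobenius norm.

We use four published results.

* **(F1)** (O'Donnell, 2014, Chapter 11.) If $z,z'$ are standard Gaussian vectors with correlation $r$, then $\mathbb E\langle h(z),h(z')\rangle=\sum_j r^j\|h_j\|_2^2$. If $r\ge0$, then $\mathbb E|h(z)||h(z')|\le\|h\|_{1+r}^2$.
* **(F2)** (Integrated form of Tropp, 2015, Theorem 4.1.1.) For $d_1\times d_2$ matrices $B_i$ and $q\ge\max\{2,\log(d_1+d_2)\}$,
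$$\Big(\mathbb E\big\|\textstyle\sum_i z_iB_i\big\|^q\Big)^{1/q}\le C\sqrt q\,\max\Big\{\big\|\sum_iB_iB_i^\top\big\|,\big\|\sum_iB_i^\top B_i\big\|\Big\}^{1/2}.$$
* **(F3)** (Lovász and Vempala, 2006.) Suppose a convex body contains a ball of radius $r_1$ and lies in a ball of radius $r_2$. Hit-and-run, started at distance $d$ from the boundary, is within $\delta$ of uniform in total variation after $Cn^3(r_2/r_1)^2\log(r_2/(d\delta))$ steps.
* **(F4)** (Nisan, 1992.) A computation with $s$ bits of state that reads $2^r$ random bits once, where $r\le s$, is fooled with error $2^{-s}$ by a generator with $O(sr)$ seed bits. The generator runs in polynomial time and space $O(sr)$.

### 1.2 Prior work

**Fixed-point iterations.** The rate above for the iteration of Halpern (1967) is due to Lieder (2021) and, in an equivalent form, Kim (2021). Park and Ryu (2022) proved the matching lower bound and treated contractions. Their bound concerns dimensions larger than the iteration count.

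**Cutting-plane methods.** Polylogarithmic dependence on $1/\varepsilon$ is classical for convex minimization (Nemirovski and Yudin, 1983; Vaidya, 1996; Bertsimas and Vempala, 2004) and for Euclidean fixed points (Huang, Khachiyan, and Sikorski, 1999). These methods store an ellipsoid, a polytope, or at least $n$ sample points. Polynomial-time methods have recently been found for even $\ell_p$-norms (Daskalakis, Farina, and Zhang, 2026) and for the $\ell_\infty$-norm (see Fearnley, 2026). Their concern is time rather than memory.

**Memory lower bounds.** Woodworth and Srebro (2019) asked for the first-order complexity of Lipschitz convex minimization under a memory constraint. Marsden et al. (2022), Blanchard, Zhang, and Jaillet (2023a), and Chen and Peng (2023) showed that limited memory rules out the optimal $\tilde O(n)$ query count. These lower bounds are polynomial in $n$.

For feasibility problems, Blanchard (2024) proved that deterministic methods with $n^{2-\Omega(1)}$ memory need polynomially many queries in $1/\varepsilon$. He proved a similar bound for randomized methods with memory below $n^{5/4}$. His separation oracle changes its answers over time, whereas our method relies on repeating queries.

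**Memory-efficient methods.** The closest upper bound we know is the recursive cutting-plane method of Blanchard, Zhang, and Jaillet (2023b). For a parameter $r$, it uses $O((n^2/r)\log(1/\varepsilon))$ bits and $(C(n/r)\log(1/\varepsilon))^r$ queries, and it needs no smoothness. Its query count is exponential in a power of $n$ once the memory is $n^{2-\Omega(1)}$.

**Borrowed techniques.** Alternating between sampling and rounding follows Bertsimas and Vempala (2004). Measuring a body by the Gaussian mean of its gauge is the idea behind the $\ell$-position (Figiel and Tomczak-Jaegermann, 1979). The symmetry of moment tensors is also central to stochastic localization (Eldan, 2013; Chen, 2021). Our determinant routine is the trace method (Csanky, 1976) with Chinese remaindering.

### 1.3 Contributions

First, we prove that a random section of dimension $\tilde O(\sqrt m)$ captures curvature spread over $m$ directions (Theorem 3.1). Second, we use this to minimize any $f\in\mathcal F_\rho$ in time $\mathrm{poly}(n,L)$ with $O(n^{5/3}L^5)$ bits (Theorem 4.1). Third, we extend the result to minimax problems (Theorem 5.1).

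For example, if $\rho$ and $1/\varepsilon$ are quasipolynomial in $n$, the method runs in polynomial time with $\tilde O(n^{5/3})$ bits. All methods we know with comparable memory need superpolynomially many queries in this regime.

## 2 From fixed points to convex bodies

Let
$$\bar f(x)=f(x)+(|x|-1)_+^3,\qquad K_t=\{x:\bar f(x)\le t\}.$$
Then $\bar f\ge f$, and both functions have minimum value $f_\star\ge-1/2$. We only use levels with $f_\star+\varepsilon/5\le t\le2$. Each such $K_t$ lies in the ball of radius $3$ and contains a ball of radius $\varepsilon/10$. Also, $K_2$ contains the unit ball.

Call $p$ a *$\kappa$-center* of $K=K_t$ if $K-K\subseteq\kappa(K-p)$. The *gauge* of $K$ about $p$ is
$$g(x)=\inf\{s>0:p+x/s\in K\}.$$

**Lemma 2.1.** Let $p$ be a $\kappa$-center with $\kappa\le2^{O(L)}$. Then $g$ is convex, positively homogeneous, and $C^2$ away from $0$. Moreover:

1. $|\langle\nabla g(x),u\rangle|\le\kappa$ for all $x\ne0$ and $u\in K-K$.
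2. $g(x)\le2^{O(L)}|x|$ and $\|\nabla^2g(x)\|\le2^{O(L)}/|x|$.
3. On a shell $2^{-O(L)}\le|x|\le2^{O(L)}$, the functions $g,\nabla g,\nabla^2g$ are $2^{O(L)}$-Lipschitz. Each of their entries can be computed deterministically to accuracy $2^{-O(L)}$ in polynomial time with $O(nL)$ bits.

Given a preconditioner $A\succ0$, choose $R$ with $R^\top AR=I$ and define
$$G(z)=g(Rz),\qquad H=\nabla^2G,\qquad Q=\mathbb E\,G(z),\qquad S=\mathbb E\,H(z).$$

**Lemma 2.2.** We have
$$S=\mathbb E[\nabla G(z)z^\top],\qquad \operatorname{tr}S=Q,\qquad H(z)z=0,\qquad|\nabla G|\le\sqrt{2\pi}\,Q.$$
The number $Q$ does not increase when $A$ increases in the semidefinite order. For $u\in K-K$,
$$(R^{-1}u)^\top S\,(R^{-1}u)\le\kappa|u|_A. \tag{1}$$

Thus making $Q$ small places an $A$-ball inside $K$. Inequality (1) says that adding curvature to $A$ will keep $K$ inside a larger $A$-ball.

## 3 Compressing curvature

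There are two ways to improve $A$, depending on the spectrum of $S$. If $S$ has no large eigenvalue, we use a random section. Let $\Xi$ be an $n\times k$ standard Gaussian matrix, let $\theta$ be uniform on the unit sphere of $\mathbb R^k$, and set
$$\hat S=\mathbb E_\theta\,H(\Xi\theta).$$

**Theorem 3.1.** Let $G\ge0$ be convex, positively homogeneous, and $C^2$ away from $0$. Suppose that, for some $1\le m\le n$ and $\ell\ge3\log n$,
$$S\preceq\frac Qm I,\qquad\|\operatorname{tr}H\|_2\le\frac{e^\ell Q}{n}.$$
If $k\ge C\ell^3\sqrt m$, then with probability at least $0.98$,
$$\operatorname{tr}\hat S\ge0.9\,Q,\qquad\|\hat S\|_F\le 2Q/\sqrt m .$$

The conclusion says that $\hat S$ is spread over $\Omega(m)$ directions, although it is determined by about $\sqrt m$ vectors. Convexity is used here in an essential way. The analogous statement fails for the positive semidefinite field $zz^\top$, whose mean is $I$ but whose average over a section has rank at most $k$.

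The Hessian may be concentrated on an exponentially small set, so we estimate $\hat S$ by importance sampling. Fix $\tau>0$. Draw a uniform orthonormal pair $\theta,\eta\in\mathbb R^k$ and a uniform $\omega\in[0,1]$. Put
$$y(s)=\Xi(\theta+s\eta),\qquad W(s)=\langle\nabla G(y(s))-\nabla G(y(0)),\,\Xi\eta\rangle+\tau s .$$
The function $W$ is strictly increasing. Solve $W(s)=\omega W(1)$ by bisection, and set
$$Z=\frac{W(1)}{W'(s)}\,H(y(s)). \tag{2}$$

**Lemma 3.2.** Assume the hypotheses of Theorem 3.1, and let $0.99Q\le\tau\le1.01Q$. Let $N$ be the average of $J=Cn^4$ samples (2) that use the same $\Xi$ and pairwise independent triples $(\theta,\eta,\omega)$. Then $\mathbb EN\preceq S$, and with probability at least $0.9$,
$$\log\det\Big(I+\frac m\tau N\Big)\ge\frac m{50}.$$

If instead $S$ has a large eigenvalue, a single vector makes progress.

**Lemma 3.3.** Let $m\le n$, and let $w$ be a unit vector with $w^\top Sw\ge Q/(10m)$. Replacing $A$ by $A+R^{-\top}ww^\top R^{-1}$ multiplies $Q$ by at most $1-1/(CmL)$.

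### 3.1 Proof outline of Theorem 3.1

Let $r=\langle\theta,\theta'\rangle$ for independent uniform $\theta,\theta'$. Then
$$\mathbb E\|\hat S-S\|_F^2=\sum_{j\ge1}\mathbb E[r^j]\,\|H_j\|_2^2 .$$
The odd terms vanish, and hypercontractivity bounds the terms with $j\ge4$ by $\tilde O(Q^2/k^2)$. For $j=2$ it gives only $\tilde O(Q^2/k)$, which would save no memory.

However, $H$ is a Hessian, so $H_2$ is described by a fully symmetric tensor of order four. Positivity of $H$ controls the flattenings of this tensor, and (F2) then gives $\|H_2\|_2^2=\tilde O(Q^2/\sqrt m)$. Both error terms become $O(Q^2/m)$ at $k=\tilde O(\sqrt m)$. The full proof is in Appendix B.

## 4 The subquadratic-memory method

Set
$$m=\lceil n^{2/3}\rceil,\quad k=\lceil CL^3\sqrt m\rceil,\quad U=n^2L^3,\quad\delta=\frac1{100U},$$
$$\kappa=\frac{n(n+1)}\delta,\quad P_1=\Big(\frac{4mn\kappa}\delta\Big)^2,\quad P=3UP_1 .$$
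Start with $t=2$, $p=0$, and $A=I$. Each stage has three steps.

**1. Descend.** Starting from $p$, perform $\lceil(12P)^2\rceil+1$ iterations of
$$x\leftarrow x-\frac1{12}\,\frac{RR^\top\nabla\bar f(x)}{|R^\top\nabla\bar f(x)|},$$
stopping early if the gradient vanishes. Let $\bar x$ be the iterate of least value. If $t-\bar f(\bar x)\le\varepsilon/2$, return $\bar x$. Otherwise set $t\leftarrow(t+\bar f(\bar x))/2$.

**2. Center.** Run hit-and-run in $K_t$ from $\bar x$, in the coordinates $R^{-1}x$, until its law is within $\delta$ of uniform. Let $p$ be the endpoint, and let $g$ be the gauge of $K_t$ about $p$.

**3. Round.** Repeat the following. Using $J'=Cn^3/\delta$ pairwise independent Gaussian vectors, define the implicit estimate
$$\tilde S=\frac1{J'}\sum_i\nabla G(z_i)z_i^\top,\qquad\tau=\operatorname{tr}\tilde S.$$
If $\tau\le1$, end the stage. Otherwise find a unit vector $v$ with $|\tilde Sv|\ge\|\tilde S\|/2$. If $|\tilde Sv|\ge\tau/(4m)$, put $w=\tilde Sv/|\tilde Sv|$ and perform
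$$A\leftarrow A+R^{-\top}ww^\top R^{-1}. \tag{Spike}$$
If not, draw a fresh $\Xi$, form $N$ as in Lemma 3.2, and perform
$$A\leftarrow A+\frac m\tau R^{-\top}NR^{-1}. \tag{Section}$$

The matrix $A$ is never stored. For (Spike), we store the vector $R^{-\top}w$. For (Section), we store $Y=R\Xi$, the numbers $t,\tau$, the point $p$, and a short seed for the samples. In the original coordinates, a sample is
$$R^{-\top}ZR^{-1}=\frac{W(1)}{W'(s)}\nabla^2g\big(Y(\theta+s\eta)\big), \tag{3}$$
$$W(s)=\big\langle\nabla g(Y(\theta+s\eta))-\nabla g(Y\theta),\,Y\eta\big\rangle+\tau s.$$
These expressions do not involve $R$. Every term of $A$ can therefore be recomputed from its own record, without recursion through earlier terms.

The method aborts if it exceeds the time or memory bounds below.

**Theorem 4.1.** Let $f\in\mathcal F_\rho$. With probability at least $2/3$, the method returns $x$ with $f(x)-f_\star\le\varepsilon$. It uses $\mathrm{poly}(n,L)$ time and oracle calls, and $O(n^{5/3}L^5)$ bits of memory.

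Applying the theorem with $\varepsilon^2/2$ gives the fixed-point statement.

**Corollary 4.2.** With the same resources, one finds $x$ with $|x-\mathbb Tx|\le\varepsilon$ for $\mathbb T=\mathbb I-\nabla f$.

### 4.1 Proof outline of Theorem 4.1

Between stages, we maintain
$$\{x:|x-p|_A\le1/3\}\subseteq K_t,\qquad|u|_A\le P\ \text{ for all }u\in K_t-K_t. \tag{4}$$
This makes steps 1 and 2 run in polynomial time. The outer bound follows from (1), and it does not deteriorate from stage to stage.

Each (Spike) update stores one vector and reduces $Q$, so there are $O(mL^3)$ of them. Each (Section) update stores $k$ vectors and usually raises $\log\det A$ by $\Omega(m)$. Since $\log\det A=O(nL)$, there are $O(nL/m)$ of these. The number of stored vectors is
$$O\big(mL^3+nL^4/\sqrt m\big)=O(n^{2/3}L^4).$$
The full proof is in Appendix C.

## 5 Extension to minimax problems

Let $\varphi\colon\mathbb R^n\times\mathbb R^n\to\mathbb R$ be convex-concave and $C^2$, with $\varphi(0)=0$, $1$-Lipschitz gradient, $\rho$-Lipschitz Hessian, and a saddle point in the unit ball. The operator $\mathbb A=(\nabla_x\varphi,-\nabla_y\varphi)$ is maximal monotone. Its reflected resolvent $\mathbb T=2(\mathbb I+\mathbb A)^{-1}-\mathbb I$ is nonexpansive and satisfies $|\zeta-\mathbb T\zeta|\le2|\mathbb A\zeta|$.

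**Theorem 5.1.** Given a value oracle for $\varphi$, one can find $\zeta$ with $|\mathbb A\zeta|\le\varepsilon$, with probability at least $0.6$, in time $\mathrm{poly}(n,L)$ and with $O(n^{5/3}L^6)$ bits.

The proof nests Theorem 4.1 inside itself. The inner calls must be made repeatable, which we do with (F4).

## 6 Conclusion

For smooth convex and convex-concave objectives, polylogarithmic dependence on $1/\varepsilon$ is compatible with subquadratic memory. Any superpolynomial lower bound for memory $n^{2-\Omega(1)}$ must therefore use harder instances than these. The result concerns complexity only: our polynomial has a large degree, and we make no claim of practical efficiency.

Three questions remain. The first is whether the exponent $5/3$ can be lowered to $1$. The second is whether the Hessian assumption can be removed; we rely on it to read the local curvature in (3). The third is whether the result extends to all nonexpansive operators, for which no sublevel sets are available.

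## A Omitted proofs of Section 2

**Proof of Lemma 2.1.** Since $K-K$ is symmetric and contained in $\kappa(K-p)$, we have $g(\pm u)\le\kappa$ on $K-K$. Every subgradient $v$ of $g$ satisfies $\langle v,u\rangle\le g(u)$, which gives part 1. As $K-K$ contains the ball of radius $\varepsilon/10$ about $0$, we also get $g(x)\le10\kappa|x|/\varepsilon$.

The point $p+(p-x_\star)/\kappa$ lies in $K$. By convexity,
$$t-\bar f(p)\ge\frac{t-f_\star}{\kappa+1}.$$
For $x\ne0$, let $y=p+x/g(x)$ and $d=\langle\nabla\bar f(y),y-p\rangle$. Then $d\ge t-\bar f(p)\ge2^{-O(L)}$. Implicit differentiation of $\bar f(y)=t$ gives
$$\nabla g(x)=\frac{\nabla\bar f(y)}d,\qquad\nabla^2g(x)=\frac{\Pi^\top\nabla^2\bar f(y)\,\Pi}{d\,g(x)},\qquad\Pi=I-(y-p)\nabla g(x)^\top .$$
We have $g(x)\ge|x|/6$, and the first two derivatives of $\bar f$ are bounded and Lipschitz on $K$ with constants $O(1+\rho)$. The remaining bounds follow. To evaluate the formulas, find $y$ by bisection and compute derivatives of $\bar f$ by finite differences with step $2^{-O(L)}$. ∎

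**Proof of Lemma 2.2.** The Hessian is locally integrable and has no singular part at $0$. Gaussian integration by parts gives the formula for $S$. Euler's identities give $\operatorname{tr}S=\mathbb E\langle\nabla G(z),z\rangle=Q$ and $H(z)z=0$.

Every subgradient $v$ satisfies $G(z)\ge\langle v,z\rangle_+$, so $Q\ge|v|/\sqrt{2\pi}$. Monotonicity in $A$ follows from Jensen's inequality, because $Q$ is the mean of $g$ under $N(0,A^{-1})$.

Finally, with $\bar u=R^{-1}u$,
$$\bar u^\top S\bar u=\mathbb E\big[\langle\nabla g(Rz),u\rangle\langle z,\bar u\rangle\big]\le\kappa|\bar u|=\kappa|u|_A .\qquad∎$$

## B Omitted proofs of Section 3

### B.1 Proof of Theorem 3.1

**Lemma B.1.** If $\|h\|_1\le\alpha$ and $\|h\|_2\le e^\ell\alpha$ with $\ell\ge1$, then
$$\|h\|_{1+1/\ell}\le e^2\alpha,\qquad\sum_j\ell^{-j}\|h_j\|_2^2\le e^4\alpha^2 .$$

*Proof.* Hölder's inequality gives $\|h\|_{1+1/\ell}\le\|h\|_1^{1-\vartheta}\|h\|_2^\vartheta$ with $\vartheta=2/(\ell+1)$. This is the first bound. The second follows from (F1) with $r=1/\ell$. ∎

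**Lemma B.2.** Under the hypotheses of Theorem 3.1, $\|H_2\|_2^2\le C\ell^2Q^2/\sqrt m$.

*Proof.* Define
$$M_{abcd}=\mathbb E\big[H_{ab}(z)(z_cz_d-\delta_{cd})\big],$$
where $\delta_{cd}$ is the Kronecker symbol. Two integrations by parts express $M_{abcd}$ as the mean of $G$ times the Hermite polynomial indexed by $a,b,c,d$. Hence $M$ is symmetric in all four indices. Writing $M_{cd}$ for the matrix $(M_{abcd})_{a,b}$, we have
$$H_2(z)=\tfrac12\sum_{c,d}M_{cd}(z_cz_d-\delta_{cd}).$$

We first bound two flattenings of $M$. For a unit vector $u$, positivity of $H$ gives $|Hu|^2\le(\operatorname{tr}H)(u^\top Hu)$. Thus $\|Hu\|_1\le Q/\sqrt m$. Also $|Hu|\le\operatorname{tr}H$. By Lemma B.1,
$$\sum_{b,c,d}\Big(\sum_au_aM_{abcd}\Big)^2=2\|(Hu)_2\|_2^2\le\frac{2e^4\ell^2Q^2}m. \tag{5}$$

Next let $X$ be symmetric with $\|X\|_F=1$, and put $h=\langle X,H\rangle$. Then $|h|\le\operatorname{tr}H$, and
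$$\|h\|_1\le\big\langle(X^2)^{1/2},S\big\rangle\le\|S\|_F\le Q/\sqrt m.$$
Using $M_{abcd}=M_{bcad}$ and Lemma B.1,
$$\sum_{a,d}\Big(\sum_{b,c}M_{abcd}X_{bc}\Big)^2=2\|h_2\|_2^2\le\frac{2e^4\ell^2Q^2}m. \tag{6}$$
The same bound holds for nonsymmetric $X$, since only its symmetric part contributes.

Let $\tilde z$ be an independent copy of $z$. The vectors $z'=(z+\tilde z)/\sqrt2$ and $z''=(z-\tilde z)/\sqrt2$ are independent standard Gaussians, and
$$H_2(z)=\mathbb E_{\tilde z}\sum_{c,d}M_{cd}\,z'_cz''_d .$$
Take $q=\ell+1$. Apply Jensen's inequality, and then (F2) in $z'$ with $z''$ fixed. This gives
$$\big(\mathbb E\|H_2(z)\|^q\big)^{1/q}\le C\sqrt q\,\Big(\mathbb E\big\|\textstyle\sum_dz''_dV_d\big\|^q\Big)^{1/q},$$
where $V_d$ is the $n\times n^2$ matrix with entries $(V_d)_{a,(b,c)}=M_{abcd}$. Inequality (5) bounds $\|\sum_dV_dV_d^\top\|$, and (6) bounds $\|\sum_dV_d^\top V_d\|$. A second application of (F2) yields
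$$\big(\mathbb E\|H_2(z)\|^q\big)^{1/q}\le C\ell^2Q/\sqrt m .$$

Finally, by orthogonality, positivity of $H$, Hölder's inequality, and Lemma B.1,
$$\|H_2\|_2^2=\mathbb E\langle H,H_2\rangle\le\mathbb E\big[\operatorname{tr}H\cdot\|H_2\|\big]\le\|\operatorname{tr}H\|_{1+1/\ell}\big(\mathbb E\|H_2\|^q\big)^{1/q}\le\frac{C\ell^2Q^2}{\sqrt m}.\qquad∎$$

**Proof of Theorem 3.1.** For fixed unit vectors $\theta,\theta'$, the vectors $\Xi\theta,\Xi\theta'$ are standard Gaussians with correlation $r=\langle\theta,\theta'\rangle$. By (F1),
$$\mathbb E\|\hat S-S\|_F^2=\sum_{j\ge1}\mathbb E[r^j]\,\|H_j\|_2^2 .$$
For independent uniform $\theta,\theta'$, the odd moments of $r$ vanish. Since $k\ge4\ell^3$,
$$\mathbb Er^2=\frac1k,\qquad\mathbb Er^4\le\frac3{k^2},\qquad\mathbb P(|r|>1/\ell)\le2e^{-k/(2\ell^2)}\le2e^{-2\ell}.$$

We have $\|H\|_F\le\operatorname{tr}H$, so Lemma B.1 applies to $H$ with $\alpha=Q$. When $|r|\le1/\ell$, it bounds the sum of $r^j\|H_j\|_2^2$ over even $j\ge4$ by $e^4(\ell r)^4Q^2$. For other $r$, this sum is at most $\|H\|_2^2\le e^{2\ell}Q^2/n^2$. Together with Lemma B.2,
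$$\mathbb E\|\hat S-S\|_F^2\le\frac{C\ell^2Q^2}{k\sqrt m}+\frac{3e^4\ell^4Q^2}{k^2}+\frac{2Q^2}{n^2}\le\frac{Q^2}{100m}.$$

The same expansion for the scalar function $\operatorname{tr}H$, now bounding all even $j\ge2$ by Lemma B.1, gives
$$\mathbb E(\operatorname{tr}\hat S-Q)^2\le\frac{e^4\ell^2Q^2}k+\frac{2Q^2}{n^2}\le\frac{Q^2}{10^4}.$$
Markov's inequality and $\|S\|_F\le Q/\sqrt m$ complete the proof. ∎

### B.2 Proof of Lemma 3.2

Write $b=\Xi\eta$. Then $W'(s)=b^\top H(y(s))b+\tau$, and the sampled value of $s$ has density $W'(s)/W(1)$. For any bounded measurable $\chi$,
$$\mathbb E_\omega[\chi(s)Z]=\int_0^1\chi(s)H(y(s))\,ds. \tag{7}$$
The vector $(\theta+s\eta)/\sqrt{1+s^2}$ is uniform on the sphere, and $H$ is homogeneous of degree $-1$. Therefore
$$\mathbb E[Z\mid\Xi]=c_0\hat S,\qquad c_0=\int_0^1\frac{ds}{\sqrt{1+s^2}}\in(0.88,1).$$
In particular, $\mathbb EN=c_0S\preceq S$.

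We now truncate the samples, for the analysis only. Put $D=2\cdot10^6n$, and call a sample *good* if $\operatorname{tr}H(y(s))\le D\,b^\top H(y(s))b$.

Fix $\theta,\eta,s$. The vector $y^\perp=\Xi(\eta-s\theta)$ is independent of $y=y(s)$, and $b=(y^\perp+sy)/(1+s^2)$. Since $H(y)y=0$, conditionally on $y$ the number $b^\top H(y)b$ is at least $\xi^2\operatorname{tr}H(y)/(2n)$ for a standard normal $\xi$. The inequality defining goodness thus fails with conditional probability at most $\sqrt{2n/D}=10^{-3}$. By (7),
$$\mathbb E\big[\operatorname{tr}Z\cdot\mathbf 1_{\text{not good}}\big]\le10^{-3}Q.$$

Let $S'=\mathbb E[Z\mathbf 1_{\text{good}}\mid\Xi]$, so that $0\preceq S'\preceq c_0\hat S$. By Theorem 3.1 and Markov's inequality, with probability at least $0.97$,
$$\operatorname{tr}S'\ge0.69\,Q,\qquad\|S'\|_F\le2Q/\sqrt m .$$

A good sample satisfies
$$\|Z\|_F\le\operatorname{tr}Z\le DW(1)\le D(6Q|b|+2Q).$$
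Hence $\mathbb E\|Z\mathbf 1_{\text{good}}\|_F^2\le80D^2nQ^2$. Let $N'\preceq N$ be the average of the $J$ truncated samples. Pairwise independence and $J=Cn^4$ give $\|N'-S'\|_F\le Q/(10\sqrt n)$ with probability at least $0.99$.

On these events, $\operatorname{tr}N'\ge Q/2$ and $\|N'\|_F\le3Q/\sqrt m$. So $X=(m/\tau)N'$ has $\operatorname{tr}X\ge0.49m$ and $\|X\|_F^2\le9.2m$. By $\log(1+x)\ge x/(1+x)$ and Cauchy–Schwarz,
$$\log\det\Big(I+\frac m\tau N\Big)\ge\operatorname{tr}\big(X(I+X)^{-1}\big)\ge\frac{(\operatorname{tr}X)^2}{\operatorname{tr}X+\|X\|_F^2}\ge\frac m{50}.\qquad∎$$

### B.3 Proof of Lemma 3.3

Let $\phi(s)=\mathbb E\,G(z-\langle z,w\rangle w+sw)$. This function is convex and $3Q$-Lipschitz, so the measure $\nu=\phi''$ has mass at most $6Q$. For a standard normal $\xi$ with density $\gamma$, put $\psi(\sigma)=\mathbb E\phi(\sigma\xi)$. The old value of $Q$ is $\psi(1)$, and the new value is $\psi(1/\sqrt2)$. Integration by parts gives
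$$\psi'(\sigma)=\int\gamma(s/\sigma)\,\nu(ds)\ge0,\qquad\psi'(1)=w^\top Sw\ge\frac Q{10m}.$$

Suppose $\sigma^{-2}=1+a$ with $0\le a\le1/L$. Then $\gamma(s/\sigma)\ge\gamma(s)^{1+a}$, and Jensen's inequality gives
$$\psi'(\sigma)\ge\psi'(1)\Big(\frac{\psi'(1)}{6Q}\Big)^a\ge\psi'(1)(60m)^{-1/L}\ge\frac Q{Cm}.$$
The last step uses $L\ge\log n$. These values of $\sigma$ fill a subinterval of $[1/\sqrt2,1]$ of length at least $1/(4L)$. Integrating proves the lemma. ∎

## C Omitted proofs of Section 4

We first analyze the method in real arithmetic, for as long as it has made at most $U$ updates. We then show that this limit is not reached and describe the finite-precision implementation.

### C.1 Good events

Conditionally on the past, each of the following fails with probability at most $\delta$ whenever it is relevant.

1. $\|\tilde S-S\|_F\le Q/(1000n)$. This follows from $\mathbb E\|\nabla G(z)z^\top\|_F^2\le9nQ^2$ and pairwise independence. It implies $|\tau-Q|\le Q/1000$.
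2. The average of the $|z_i|$ is at most $\sqrt n/\delta$.
3. $N\preceq(n/\delta)S$. Indeed, $\mathbb EN\preceq S$ forces the range of $N$ into that of $S$ almost surely. Apply Markov's inequality to $\operatorname{tr}(S^+N)$, where $S^+$ is the pseudoinverse.

Moreover, the point $p$ from step 2 is a $\kappa$-center except with probability $2\delta$. To see this, let $o$ be the centroid of $K=K_t$. The Minkowski–Radon inclusion $-(K-o)\subseteq n(K-o)$ gives $K-K\subseteq(n+1)(K-o)$. A uniform point $p$ lies in $o+(1-\delta/n)(K-o)$ with probability at least $1-\delta$. In that case $K-p\supseteq(\delta/n)(K-o)$, as required.

We will see that there are $O(L)$ stages. By a union bound, all these events hold with probability at least $0.9$. Assume that they do.

### C.2 The invariant

The initial state satisfies (4). Let $u\in K_t-K_t$ at any later time. Each past update was made for a body containing $K_t$, from a matrix no larger than the current $A$, and with $\tau>1$.

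For a (Spike) update, the stored vector is
$$R^{-\top}w=\frac1{J'|\tilde Sv|}\sum_i\nabla g(Rz_i)\langle z_i,v\rangle .$$
By Lemma 2.1, its inner product with $u$ has absolute value at most $4m\kappa\sqrt n/\delta$.

By event 3 and (1), a (Section) update adds at most $(mn\kappa/\delta)|u|_A$ to $|u|_A^2$. Summing over all updates,
$$|u|_A^2\le36+UP_1(1+|u|_A),$$
and hence $|u|_A\le P$. Since $K_t-K_t$ contains the ball of radius $\varepsilon/10$ about $0$, we have throughout the run
$$I\preceq A\preceq(10P/\varepsilon)^2I\preceq2^{O(L)}I. \tag{8}$$

A stage ends with $\tau\le1$. Then $G$ is $3$-Lipschitz by Lemma 2.2, which gives the first half of (4).

### C.3 Descent and centering

Let $\Delta=t-f_\star$ at the start of a stage. The set $x_\star+(K_t-x_\star)/4$ consists of points of value at most $f_\star+\Delta/4$. By (4), it contains an $A$-ball of radius $1/12$ about a point $y$ with $|y-p|_A\le P$.

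Suppose an iterate $x$ has value greater than $f_\star+\Delta/4$. Convexity gives
$$\langle\nabla\bar f(x),x-y\rangle\ge\tfrac1{12}|R^\top\nabla\bar f(x)|,$$
so the next step decreases $|x-y|_A^2$ by at least $1/144$. This can happen at most $(12P)^2$ times in a row. Hence $\bar f(\bar x)\le f_\star+\Delta/4$.

If the method returns, then $\Delta\le2\varepsilon/3$, and $\bar x$ is an $\varepsilon$-minimizer. Otherwise the new gap lies in $[\Delta/2,5\Delta/8]$ and exceeds $\varepsilon/4$. Thus there are $O(L)$ stages.

The new sublevel set contains $x_\star+(K_t-x_\star)/2$, and therefore an $A$-ball of radius $1/6$. Its $A$-diameter is at most $P$. The value of $\bar x$ is at least $\varepsilon/4$ below the new level, so its distance from the boundary is at least $2^{-O(L)}$. By (F3), step 2 needs polynomially many moves.

### C.4 Counting updates

Put $e=\|\tilde S-S\|\le Q/(1000n)$.

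Consider a (Spike) update, and let $\lambda=|\tilde Sv|$. Then $e\le\lambda/200$ and $\|S\|\le2\lambda+e$. Also,
$$\lambda=w^\top\tilde Sv\le\sqrt{(w^\top Sw)\|S\|}+e .$$
It follows that $w^\top Sw\ge0.49\lambda\ge Q/(10m)$, so Lemma 3.3 applies.

Within a stage, $Q$ starts at $2^{O(L)}$ or less and never increases. Updates occur only while $Q\ge0.99$. Hence there are $O(mL^2)$ (Spike) updates per stage, and $O(mL^3)$ in total.

At a (Section) update,
$$\|S\|\le\frac\tau{2m}+e\le\frac Qm.$$
Lemma 2.1 and (8) give $\|H(z)\|\le2^{O(L)}/|z|$. Since $Q\ge0.99$ and $\mathbb E|z|^{-2}\le1$, the hypotheses of Theorem 3.1 hold with $\ell=O(L)$.

By Lemma 3.2, each such update increases $\log\det A$ by at least $m/50$ with conditional probability at least $0.9$. By (8), this can happen only $O(nL/m)$ times. A binomial tail bound shows that there are $O(nL/m)$ (Section) updates, except with probability $0.01$. The total number of updates is therefore less than $U$.

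### C.5 Implementation

**Seeds.** To obtain $J$ pairwise independent uniform strings, store $\lceil\log_2(J+1)\rceil$ independent strings. The $i$-th output is the exclusive-or of the subset indexed by the binary digits of $i$. Use these outputs to generate the triples $(\theta,\eta,\omega)$, and likewise the vectors $z_i$.

For the analysis, append independent random low-order bits to every generated number. This couples the samples to exactly distributed, pairwise independent ones.

**Precision.** Use $\beta=CL$ bits after the binary point. We may exclude the events that a sampled point or segment passes within $2^{-O(L)}$ of the origin, or that a uniform variable lies that close to an endpoint. Their total probability is below $0.01$.

Outside these events, Lemma 2.1, (8), and $W'\ge\tau>1$ show that (3) and $\tilde S$ are $2^{O(L)}$-Lipschitz functions of their data. The constants do not depend on $\beta$. We can therefore evaluate them to any prescribed accuracy $2^{-O(L)}$.

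Round each update deterministically to a symmetric matrix, and add a multiple $2^{-O(L)}I$ that covers the rounding error. The computed update then lies, in the semidefinite order, between the ideal update and the ideal update plus a negligible multiple of $I$. Define $A$ as $I$ plus the exact sum of the computed updates. This preserves both progress estimates and the bound in C.2. The remaining comparisons have slack that absorbs errors of size $2^{-O(L)}$.

For hit-and-run, the transition density from $x$ to $y$ is a constant times the reciprocal of $|x-y|^{n-1}$ times the length of the chord through $x$ and $y$. Moving $x$ by $2^{-\beta}$ changes this law by $2^{-\Omega(\beta)}$ in total variation, unless $x$ is within $2^{-\Omega(\beta)}$ of the boundary. That event has negligible probability over polynomially many moves. So the rounded walk can be coupled with the exact one. It stores $O(1)$ vectors.

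**Linear algebra.** By (3), $A$ is implicit. The determinant of an implicit matrix $B$ can be computed exactly with $O(nL)$ additional bits, as follows.

1. Scale $B$ to an integer matrix. Its determinant has $O(nL)$ bits.
2. Modulo a prime larger than $n$, compute $\operatorname{tr}B^j$ for $j\le n$ by matrix-vector products. Recover $\det B$ modulo this prime from Newton's identities.
3. Combine the residues for $O(nL)$ primes of $O(\log(nL))$ bits by Chinese remaindering, stopping once their product exceeds twice the determinant bound.

Let $A_j$ be the leading $j\times j$ block of $A$. Take the $j$-th column of $R$ to be
$$A_j^{-1}e_j\big/\sqrt{(A_j^{-1})_{jj}},$$
padded with zeros. Then $R^\top AR=I$. Cramer's rule computes each entry of $R$ from a constant number of determinants and one square root.

To find $v$, put $B=\tilde S^\top\tilde S$ and $j=\lceil\log_2n\rceil$, and take the best normalized vector among $B^je_1,\dots,B^je_n$. Some $e_i$ has a component of at least $n^{-1/2}$ along a top eigenvector. For this $i$, the Rayleigh quotient of $B$ is at least
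$$(e_i^\top B^{2j}e_i)^{1/(2j)}\ge\|B\|/\sqrt2 .$$
This gives $|\tilde Sv|\ge0.8\|\tilde S\|$, using $O(nL^2)$ bits.

**Resources.** Entries of $A$ call the oracle, entries of $R$ call entries of $A$, and the remaining routines call entries of $R$. The nesting depth is constant, so the total time is $\mathrm{poly}(n,L)$.

A (Spike) record takes $O(nL)$ bits. A (Section) record, including its seed, takes $O(knL)$ bits. The workspace takes $O(nL^2+kL^2)$ bits. The total is
$$O\Big(mL^3\cdot nL+\frac{nL}m\cdot knL\Big)=O(n^{5/3}L^5).$$
The overall failure probability is less than $1/3$. This proves Theorem 4.1. ∎

## D Omitted proofs of Section 5

**Proof of Theorem 5.1.** Let $\mu=\varepsilon/2$, and define
$$\varphi_\mu(x,y)=\varphi(x,y)+\frac\mu2\big(|x|^2-|y|^2\big),\qquad F(x)=\max_y\varphi_\mu(x,y).$$
The saddle point $\zeta_\mu$ of $\varphi_\mu$ satisfies $\mathbb A\zeta_\mu=-\mu\zeta_\mu$. Monotonicity against a saddle point of $\varphi$ gives $|\zeta_\mu|\le1$.

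The maximizer $y(x)$ is $1/\mu$-Lipschitz, and $F$ is $\mu$-strongly convex. Its Hessian is the Schur complement of the $y$-block in $\nabla^2\varphi_\mu(x,y(x))$. Thus $\nabla F$ and $\nabla^2F$ are $2^{O(L)}$-Lipschitz. For $|x|\le2^{O(L)}$, we also have $|y(x)|\le2^{O(L)}$. After scaling and subtracting constants, Theorem 4.1 applies both to $-\varphi_\mu(x,\cdot)$ and to $F$, with $L$ increased by a constant factor.

It remains to provide a repeatable oracle for $F$. The outer method can make only $2^{O(nL)}$ distinct requests. For any one request, the inner method approximates $y(x)$ and $F(x)$ to accuracy $2^{-O(L)}$. By strong concavity, success can be certified by testing $|\nabla_y\varphi_\mu|$. Repeating the inner method $O(nL)$ times reduces its failure probability below $2^{-CnL}$.

For fixed $\varphi$ and a fixed request, this computation has $s=O(n^{5/3}L^5)$ bits of state and reads polynomially many random bits once. Replace these bits by the output of the generator in (F4), using the same seed for every request. By a union bound, with probability at least $0.99$ over the seed, the inner computation succeeds on all possible requests. It is then a deterministic oracle for $F$, and it uses $O(sL)$ bits.

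Run the outer method with this oracle to accuracy $2^{-CL}$, and append the corresponding approximate maximizer. Strong convexity gives a point $\zeta$ with $|\zeta-\zeta_\mu|\le\varepsilon/2$. Hence
$$|\mathbb A\zeta|\le|\zeta-\zeta_\mu|+\mu|\zeta_\mu|\le\varepsilon .$$
The time is polynomial, the memory is $O(n^{5/3}L^6)$, and the success probability is at least $0.99\cdot2/3>0.6$. ∎
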